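# The optimal Tracy–Widom rate for the largest eigenvalue of sample covariance matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schnelli and Xu proved that the largest eigenvalue of a sample covariance matrix with independent entries converges to the Tracy–Widom law at rate $N^{-1/3+\omega}$. Under the same hypotheses, we show that an explicit kurtosis correction to the centering gives the rate $O(N^{-2/3})$, and that this rate is optimal. We also compute how the distribution depends on the entries through order $N^{-2/3}$. No symmetry, smoothness or moment matching is assumed.

## 1. Results

Let $Y=(y_{ab})$ be an $M\times N$ matrix with independent real ($\beta=1$) or complex ($\beta=2$) entries. We make the assumptions of [SX1]:
$$
\mathbb E y_{ab}=0,\quad \mathbb E|y_{ab}|^2=1,\quad \mathbb E|y_{ab}|^p\le C_p\ \text{ for all }p,\quad M/N\to\varrho_0\in(0,\infty),\tag{1.1}
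$$
together with $\mathbb E y_{ab}^2=0$ if $\beta=2$. The entries may be discrete and need not be identically distributed.

Let $W$ be the Gaussian matrix in this class, and let $\nu_1\ge\nu_2\ge\cdots$ be the eigenvalues of $Y^*Y$. Write $\mathrm{TW}_\beta$ for the Tracy–Widom distribution function. Put
$$
\mu_x=(\sqrt{M+x}+\sqrt{N+x})^2,\qquad \theta=(M^{-1/2}+N^{-1/2})^{2/3},\qquad \sigma=(\sqrt M+\sqrt N)\,\theta^{1/2},
$$
$$
\kappa=\frac1{MN}\sum_{a,b}\Big(\mathbb E|y_{ab}|^4-1-\frac2\beta\Big),\qquad d_1=\tfrac12,\quad d_2=0 .
$$
Thus $\theta\asymp N^{-1/3}$, and $\kappa$ is the average excess kurtosis. For bounded $x$,
$$
\sigma\theta=\mu_0/\sqrt{MN},\qquad \mu_x=\mu_0+x\sigma\theta+O(N^{-1}).\tag{1.2}
$$

**Previous results.** For Gaussian entries, the rate $O(N^{-2/3})$ is due to El Karoui [EK] for $\beta=2$. For $\beta=1$ it is due to Ma [Ma], who assumes that $M\ne N$ and that $\min(M,N)$ is even. Bornemann [Bo] gives higher Gaussian corrections.

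For general entries, Wang [Wa] obtained the rate $N^{-2/9+\omega}$. The best bound known to me is that of Schnelli and Xu [SX1]:
$$
\sup_{r\ge r_0}\big|\mathbb P(\nu_1\le\mu_0+\sigma r)-\mathrm{TW}_\beta(r)\big|\le N^{-1/3+\omega}.\tag{1.3}
$$
They suspected that the exponent $1/3$ is optimal. The bounds for Wigner, generalized Wigner and sparse matrices in [SX2, SX3, BSX] also stop at this exponent.

**New results.** Fix $r_0\in\mathbb R$ and assume (1.1). Constants may depend on $r_0$, on $(C_p)$, on the sequence $M(N)$, and on $\omega$ where it appears.

**Theorem 1.**
$$
\sup_{r\ge r_0}\big|\mathbb P(\nu_1\le\mu_{\kappa-d_\beta}+\sigma r)-\mathrm{TW}_\beta(r)\big|\le CN^{-2/3}.
$$

For example, the centering for uniform $\pm1$ entries is $(\sqrt{M-5/2}+\sqrt{N-5/2})^2$. Theorem 1 follows from a comparison that is accurate beyond order $N^{-2/3}$.

**Theorem 2.** For every $\omega>0$, uniformly in $r\ge r_0$,
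$$
\mathbb P\big(\nu_1(Y)\le\mu_{\kappa-d_\beta}+\sigma r\big)=\mathbb P\big(\nu_1(W)\le\mu_{-d_\beta}+\sigma r\big)+\tfrac12\kappa\theta^2\,\mathrm{TW}_\beta''(r)+O(N^{-13/18+\omega}).
$$

**Corollary 3.**

(a) Uniformly in $r\ge r_0$,
$$
\mathbb P(\nu_1\le\mu_0+\sigma r)=\mathrm{TW}_\beta(r)-(\kappa-d_\beta)\,\theta\,\mathrm{TW}'_\beta(r)+O(N^{-2/3}).
$$
Hence the left side of (1.3) is $O(N^{-1/3})$, and it has exactly this order when $\kappa$ stays away from $d_\beta$.

(b) Fix $\beta$ and $M(N)$, and consider i.i.d. entries with a fixed law. For all but at most one value of $\kappa$, no deterministic centering and scaling achieves an error $o(N^{-2/3})$ locally uniformly in $r$.

The remainder exponent $13/18$ is not claimed to be optimal.

**Method.** We estimate the characteristic function of $\xi=(\nu_1-\mu_0)/\sigma$. At low frequencies we expand to second order around the Gaussian ensemble (Sections 3 and 4). High frequencies correspond to spectral scales below $1/N$, which the comparison in [SX1] does not reach. There we integrate by parts repeatedly along a vector field that translates the singular values near the edge (Section 5).

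Several ingredients have precedents:

- Kurtosis corrections appear in [EGP] and, for sparse matrices, in [LS, HLS].
- Regularized eigenvalues are used in [LLM], and our interpolation is that of [KY].
- The smallness of terms with unmatched indices is central to [SX1]. We give a short proof by sign symmetry.
- The self-improving comparison in Lemma 3.3 is in the spirit of [EX].
- The cancellation in Lemma 5.2(b) is that of the loop equations [Jo].

## 2. Preliminaries

### Notation

By transposition we may assume $\varrho=M/N\ge1$. Let
$$
H=\frac1{\sqrt N}\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad G(z)=(H-z)^{-1},\qquad \lambda_+=1+\sqrt\varrho .
$$
The eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ of $H$ satisfy $\nu_k=N\lambda_k^2$ for $k\le N$.

We regard the rows $a$ and columns $b$ of $Y$ as vertices, and its entries as edges $e=ab$. Each edge carries $\beta$ real coordinates, so that $H=\sum_\alpha h_\alpha\Delta_\alpha$. Here $\Delta_\alpha$ is $e_ae_b^*+e_be_a^*$ or, if $\beta=2$, possibly $ie_ae_b^*-ie_be_a^*$.

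For a tuple $\boldsymbol\alpha$ of coordinates, $\partial^{\boldsymbol\alpha}$ is the corresponding derivative in $h$, of order $|\boldsymbol\alpha|$. The edges of $\boldsymbol\alpha$ form a multigraph. Let $c(\boldsymbol\alpha)$ be its number of components and $o(\boldsymbol\alpha)$ its number of vertices of odd degree.

For a set $S$ of edges, the *hybrid* $Y^S$ is obtained by replacing the entries in $S$ with those of an independent $W$. We write $\mathbb E^S$ and $\mathbb P^S$ for its expectation and law, and $\mathbb E^W$ for the Gaussian expectation. An *admissible* matrix is a hybrid in which one prescribed entry has been multiplied by some $\tau\in[0,1]$.

We write $X\prec B$ if $\mathbb P(|X|>N^\delta B)\le N^{-D}$ for all $\delta,D>0$ and all large $N$. For functions of $H$, this is meant uniformly over admissible matrices and all other parameters. Orders of derivatives and numbers of factors are always bounded independently of $N$. Every function whose expectation we estimate is bounded by $N^C(1+\|H\|)^C$, so exceptional events contribute $O(N^{-D})$ to expectations.

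### The local law

Set $m_a=-\varrho^{-1/2}$ for rows and $m_b=-1$ for columns. Put $\mathring G_{ij}=G_{ij}-\delta_{ij}m_i$ and $z_0=\lambda_++iN^{-2/3}$. The local law [KY, Theorem 3.6] and rigidity [BEKYY, Theorem 2.10], both recalled in [SX1, §2.1], give for hybrids
$$
\max_{i,j}|\mathring G_{ij}(z_0)|\prec N^{-1/3},\qquad |\lambda_1-\lambda_+|+|\lambda_2-\lambda_+|\prec N^{-2/3}.\tag{2.1}
$$
In those references the column and row approximations are $z\tilde m(z^2)$ and $-1/(z+z\tilde m(z^2))$, where $\tilde m$ is the Marchenko–Pastur Stieltjes transform. At $z_0$ these are within $O(N^{-1/3})$ of $m_b$ and $m_a$.

The bounds (2.1) extend to admissible matrices. The first extends by the resolvent identity, since the entries of $H$ are $\prec N^{-1/2}$. For the second, a unit eigenvector for $\lambda_k$ satisfies $|u(i)|^2\le|\lambda_k-z_0|^2N^{2/3}\operatorname{Im}G_{ii}(z_0)$. Hence $\partial_\tau(\lambda_k-z_0)^{-1}\prec N^{-1/6}$, which is negligible compared with $|\lambda_k-z_0|^{-1}$ at $\tau=1$ for $k=1,2$.

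By a diagonal argument, choose a deterministic $\ell$ with $2N^{-2/3}\le\ell\prec N^{-2/3}$ such that
$$
\Omega=\{H:\ |\lambda_k-\lambda_+|<\ell/2\text{ for }k=1,2\}
$$
has probability $1-O(N^{-D})$ for every $D$, uniformly over admissible matrices. Let $\mathcal Z=\{z\notin\mathbb R:|z-\lambda_+|\le5\ell\}$. The spectral theorem and Cauchy–Schwarz give
$$
|G_{ij}(z)-G_{ij}(z_0)|\le|z-z_0|\Big(1+\frac{|z-z_0|}{|\operatorname{Im}z|}\Big)N^{2/3}\max_k\operatorname{Im}G_{kk}(z_0).
$$
Consequently
$$
\sup_{z\in\mathcal Z}\max_{i,j}N|\operatorname{Im}z|\,|\mathring G_{ij}(z)|\prec1,\qquad \#\{k:|\lambda_k-\lambda_+|\le5\ell\}\prec1,\tag{2.2}
$$
where the count is bounded by $C\ell^2N^{2/3}\operatorname{Im}\operatorname{Tr}G(z_0)$. Since $\sum_im_i=-N\lambda_+$, we also have
$$
\operatorname{Tr}G(z)+Nz=\operatorname{Tr}\mathring G(z)+N(z-\lambda_+).\tag{2.3}
$$

We use the Helffer–Sjöstrand formula with an almost analytic extension of infinite order. For a fixed smooth $g$ supported in $[-3,3]$, it reads
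$$
g\Big(\frac{H-t}\eta\Big)=\int G(z)\,d\mathfrak n(z),\qquad \int\Big(\frac\eta{|\operatorname{Im}z|}\Big)^n d|\mathfrak n|\le C_n\eta\quad(n\ge0).\tag{2.4}
$$
The measure $\mathfrak n$ is supported in the disc $|z-t|\le4\eta$. Its density is $\bar\partial$ of a compactly supported function, so it annihilates functions holomorphic near that disc.

### A regularized largest eigenvalue

Fix a smooth nondecreasing $\phi$ that vanishes on $(-\infty,-1]$, equals $e^{x/(1+x)}$ on $(-1,1]$, and is constant on $[2,\infty)$. Define $\Lambda_\eta$ as the unique solution $t$ of
$$
\mathcal N(t,H):=\operatorname{Tr}\phi\big((H-t)/\eta\big)=1 .
$$
Then
$$
\lambda_1\le\Lambda_\eta<\lambda_1+\eta,\qquad \Lambda_\eta=\lambda_1\ \text{ if }\lambda_1-\lambda_2\ge\eta.\tag{2.5}
$$
Since $\phi'\ge\phi$ on $(-\infty,0]$, we have $|\eta\partial_t\mathcal N|\ge1$ at $t=\Lambda_\eta$. Thus $\Lambda_\eta$ is smooth in $H$.

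**Lemma 2.1.** Let $N^{-2}\le\eta\le N^{-2/3}$ and $\Psi=(N\eta)^{-1}$. Put $w(\boldsymbol\alpha)=\Psi^{c(\boldsymbol\alpha)}$ if $\Psi\le1$, and $w(\boldsymbol\alpha)=\Psi^{|\boldsymbol\alpha|}$ otherwise. For $\boldsymbol\alpha\ne\emptyset$, and any fixed smooth $\phi_1$ with $\phi_1'$ supported in $[-3,3]$,
$$
\partial^{\boldsymbol\alpha}\Lambda_\eta\prec\eta\,w(\boldsymbol\alpha),\qquad \partial^{\boldsymbol\alpha}\operatorname{Tr}\phi_1\big((H-\Lambda_\eta)/\eta\big)\prec w(\boldsymbol\alpha).
$$

*Proof.* We have $\partial_\alpha\mathcal N=\eta^{-1}\operatorname{Tr}\Delta_\alpha\phi'((H-t)/\eta)$. By (2.4), for $k=|\boldsymbol\alpha|\ge1$ the derivative $(\eta\partial_t)^j\partial^{\boldsymbol\alpha}\mathcal N$ is a sum, over orderings of $\alpha_2,\dots,\alpha_k$, of terms
$$
\pm\eta^{-1}\int\operatorname{Tr}(\Delta_{\alpha_1}G\cdots\Delta_{\alpha_k}G)\,d\mathfrak n .
$$
Substitute $G_{ij}=\delta_{ij}m_i+\mathring G_{ij}$. The constant term integrates to zero. If $c(\boldsymbol\alpha)\ge2$, the cyclic product passes between distinct components at least $c(\boldsymbol\alpha)$ times, each time through an off-diagonal entry. So every surviving term has between $c(\boldsymbol\alpha)$ and $k$ factors $\mathring G$. By (2.2),
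$$
\sup_{|t-\lambda_+|\le\ell}\big|(\eta\partial_t)^j\partial^{\boldsymbol\alpha}\mathcal N\big|\prec w(\boldsymbol\alpha).
$$
The count in (2.2) gives the same bound for $\boldsymbol\alpha=\emptyset$ and $j\ge1$, with $w(\emptyset)=1$.

Now differentiate $\mathcal N(\Lambda_\eta,H)=1$. This expresses $(\eta\partial_t\mathcal N)\,\partial^{\boldsymbol\alpha}\Lambda_\eta/\eta$ as a sum of terms
$$
-\big((\eta\partial_t)^j\partial^{\boldsymbol\alpha_0}\mathcal N\big)\prod_{i=1}^j\big(\partial^{\boldsymbol\alpha_i}\Lambda_\eta/\eta\big),
$$
where $\boldsymbol\alpha_0,\dots,\boldsymbol\alpha_j$ partition $\boldsymbol\alpha$ and $0<|\boldsymbol\alpha_i|<|\boldsymbol\alpha|$ for $i\ge1$. Since $\prod_{i\ge0}w(\boldsymbol\alpha_i)\le w(\boldsymbol\alpha)$, induction proves the first claim. The same chain rule, with $\phi_1$ in place of $\phi$, proves the second. ∎

Using $\|G\|\le|\operatorname{Im}z|^{-1}$ in place of (2.2), this argument also bounds these derivatives deterministically by powers of $N$.

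### Expansions in one entry

The second identity below is the usual cumulant expansion [KKP].

**Lemma 2.2.** Let $\Phi$ be smooth and polynomially bounded together with its derivatives. Suppose $\partial^{\boldsymbol\alpha}\Phi\prec N^{4|\boldsymbol\alpha|/9}$ for all $\boldsymbol\alpha$. For each $D$ there is $K$ such that
$$
\mathbb E^S\Phi-\mathbb E^{S\cup\{e\}}\Phi=\sum_{k=3}^KN^{-k/2}\,\mathbb E^{S\cup\{e\}}T_{e,k}\Phi+O(N^{-D})\qquad(e\notin S),\tag{2.6}
$$
$$
\beta N\,\mathbb E[h_\gamma\Phi]=\mathbb E\,\partial_\gamma\Phi+\sum_{k=2}^KN^{-(k-1)/2}\,\mathbb E\,T'_{\gamma,k}\Phi+O(N^{-D}).\tag{2.7}
$$
Here $T_{e,k}$ and $T'_{\gamma,k}$ are homogeneous differential operators of order $k$ with bounded deterministic coefficients. They act on the coordinates of $e$ and of the edge of $\gamma$, respectively. Viewing the entries $y_e$ of $Y$ and $w_e$ of $W$ as vectors in $\mathbb R^\beta$,
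$$
T_{e,4}=\tfrac1{24}\big[\mathbb E(y_e\cdot\partial_e)^4-\mathbb E(w_e\cdot\partial_e)^4\big].\tag{2.8}
$$

*Proof.* Both entries are centered with covariance $\beta^{-1}I$. Define $T_{e,k}$ by the formal power series
$$
\mathbb Ee^{y_e\cdot\partial_e}\big/\mathbb Ee^{w_e\cdot\partial_e}=1+\sum_{k\ge3}T_{e,k}.
$$
This gives (2.8). Define $T'_{\gamma,k}$ from the cumulants of $y_e$ of order $k+1$ in the usual way. Both identities are then exact for polynomials of degree at most $K$ in the entry $h_e$.

Subtract from $\Phi$ its Taylor polynomial of degree $K$ at $h_e=0$. A $k$-th derivative of the remainder is bounded by $C|h_e|^{K+1-k}$ times an integral over $\tau\in[0,1]$ of derivatives of order $K+1$ at admissible matrices. The total error is therefore $\prec N^{1-(K+1)/18}$. ∎

## 3. Comparison by sign symmetry

Call $F(H)$ *tame* if it depends only on the eigenvalues, is smooth and polynomially bounded together with its derivatives, and satisfies $\partial^{\boldsymbol\alpha}F\prec1$ for all $\boldsymbol\alpha$, including $\emptyset$.

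**Lemma 3.1.** If $F$ is tame, then $\mathbb E^S\partial^{\boldsymbol\alpha}F\prec N^{-3o(\boldsymbol\alpha)/4}$.

*Proof.* We prove the bound $N^{-3o(\boldsymbol\alpha)/4}+N^{-n/2}$ for all $S$ and $\boldsymbol\alpha$, by induction on $n$. It is trivial if $n=0$ or $o(\boldsymbol\alpha)=0$.

Otherwise let $o=o(\boldsymbol\alpha)$ and choose a vertex $v$ of odd degree. Changing the sign of the row or column $v$ preserves $F$ and changes the sign of $\partial^{\boldsymbol\alpha}F$. So the expectation vanishes once all entries at $v$ are Gaussian.

Replace these $O(N)$ entries one at a time using (2.6). Each resulting term has a coefficient $O(N^{-3/2})$. Adding derivatives on the edge $vv'$ leaves the number of odd vertices unchanged, unless $v'$ is one of the $O(1)$ odd vertices of $\boldsymbol\alpha$. In that case the number may drop by two. The induction hypothesis gives
$$
\mathbb E^S\partial^{\boldsymbol\alpha}F\prec N^{-1/2}\big(N^{-3o/4}+N^{-n/2}\big)+N^{-3/2}\big(N^{-3(o-2)/4}+N^{-n/2}\big).
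$$
This is the claim for $n+1$. ∎

Let $\Theta(t)$ be the average of $\mathbb E^SF$ when each edge belongs to $S$ independently with probability $1-t$. Then $\Theta(0)=\mathbb E^WF$ and $\Theta(1)=\mathbb EF$.

**Lemma 3.2.** For tame $F$ and $j=1,2,3$,
$$
\Theta^{(j)}(t)=N^{-2j}\sum_{e_1,\dots,e_j}\mathbb E_t^{e_1,\dots,e_j}\big[T_{e_1,4}\cdots T_{e_j,4}F\big]+O_\prec(N^{-1}).
$$
The sum is over ordered tuples of vertex-disjoint edges. The expectation is taken in the same mixture of hybrids, conditioned on $e_1,\dots,e_j\in S$.

*Proof.* Differentiating the product measure gives a sum over ordered tuples of distinct edges. On each of these edges we take the difference between the original and the Gaussian law. Apply (2.6) on each edge, and let $k_i\ge3$ be the order on $e_i$.

Put $\deg v=\sum_{i:v\in e_i}k_i$. By Lemma 3.1, the terms with given orders and a given incidence pattern contribute $O_\prec(N^x)$, where
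$$
x=\sum_v\Big(1-\frac{\deg v}4-\frac34\mathbf 1_{\{\deg v\text{ odd}\}}\Big)
$$
and $v$ runs over the vertices of the pattern. The summand is zero for degree $4$. It is at most $-1/2$ for every other degree $\ge3$, and at most $-1$ for degree $\ge8$.

If some $k_i\ne4$, both ends of $e_i$ have degree different from $4$, so $x\le-1$. If all $k_i=4$ and two edges meet, some degree is at least $8$, and again $x\le-1$. The remaining terms are those displayed. ∎

**Lemma 3.3.** For $\eta\ge N^{-1}$, uniformly in $S$, we have $\mathbb P^S(\lambda_1-\lambda_2\le\eta)\prec N^{4/3}\eta^2$.

*Proof.* We start with $W$. Given $\lambda_2,\dots,\lambda_N$, the density of $\lambda_1$ on $(\lambda_2,\infty)$ is proportional to $(x-\lambda_2)^\beta e^{V(x)}$, where
$$
V'(x)=\beta\Big[\sum_{j=3}^N\frac1{x-\lambda_j}+\sum_{j=2}^N\frac1{x+\lambda_j}+\frac{M-N}x-Nx\Big]+\frac{\beta-1}x .
$$
Put $z=x+iN^{-2/3}$. Since $(x-\lambda)^{-1}\ge\operatorname{Re}(z-\lambda)^{-1}$ for $\lambda<x$,
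$$
V'(x)\ge-\beta|\operatorname{Tr}G(z)+Nz|-3\beta N^{2/3}.
$$
Fix $\delta>0$ and let $\eta_*=N^{-2/3-\delta}$. By (2.2) and (2.3), with probability $1-O(N^{-D})$ we have $V'\ge-1/\eta_*$ on $(\lambda_2,\lambda_2+\eta_*]$. This event is determined by $\lambda_2,\dots,\lambda_N$. On it, for $\eta\le\eta_*$, dilating $(\lambda_2,\lambda_2+\eta]$ onto $(\lambda_2,\lambda_2+\eta_*]$ bounds the conditional probability by $e(\eta/\eta_*)^{\beta+1}$. As $\delta$ is arbitrary, the Gaussian case follows.

Now let $p(\eta)=\max_S\mathbb P^S(\lambda_1-\lambda_2\le\eta)$ and $N^{-1}\le\eta\le N^{-2/3}$. Choose smooth nondecreasing functions $\phi_1$ and $\psi$ that rise from $0$ to $1$ on $[-3,-2]$ and $[1,2]$, respectively. Set
$$
F=\psi\big(\operatorname{Tr}\phi_1((H-\Lambda_\eta)/\eta)\big).
$$
By (2.5), $F=1$ if $\lambda_1-\lambda_2\le\eta$, and $F=0$ if $\lambda_1-\lambda_2>3\eta$. By Lemma 2.1, $F$ is tame and its derivatives are $\prec(N\eta)^{-1}$. Lemma 3.2 with $j=1$, applied to each hybrid in place of $Y$, gives
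$$
p(\eta)\prec N^{4/3}\eta^2+(N\eta)^{-1}p(3\eta)+N^{-1}.
$$
For $\eta>N^{-2/3}$ this inequality is trivial. Hence the finite number $q=\sup_{\eta\ge N^{-1+\delta}}p(\eta)/(N^{4/3}\eta^2)$ satisfies $q\prec1+N^{-\delta}q$, so $q\prec1$. Monotonicity of $p$ covers $N^{-1}\le\eta\le N^{-1+\delta}$ at the cost of a factor $N^{2\delta}$. ∎

Put $\xi_\eta=(N\Lambda_\eta^2-\mu_0)/\sigma$. By (2.5) and Lemma 3.3 at scale $N^{-1}$,
$$
\mathbb E^S|\xi-\xi_\eta|\prec N^{2/3}\eta\cdot N^{-2/3}=\eta\qquad(N^{-2}\le\eta\le N^{-1}).\tag{3.1}
$$

## 4. Low frequencies

From now on, fix $0<\epsilon<1/100$.

**Proposition 4.1.** For $|s|\le N^\epsilon$,
$$
\mathbb Ee^{is(\xi-\kappa\theta)}=\big(1-\tfrac12\kappa\theta^2s^2\big)\,\mathbb E^We^{is\xi}+O_\prec(N^{-1+12\epsilon}).
$$

*Proof.* Let $F=\exp(is\xi_{1/N})$. It is tame by Lemma 2.1. We expand $\Theta$ to second order at $t=0$.

**Step 1: the third derivative.** Among the numbers $\eta_j=2^j/N\le N^{-2/3}$, $j\ge0$, let $\hat\eta$ be the largest that is smaller than $\lambda_1-\lambda_2$. Set $\hat\eta=1/N$ if there is none. In a neighbourhood of the given $H$, the functions $\Lambda_{1/N}$ and $\Lambda_{\hat\eta}$ coincide.

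Put $\hat\Psi=(N\hat\eta)^{-1}\in[N^{-1/3},1]$. Lemma 2.1, applied at all the scales $\eta_j$, gives
$$
N^{2/3}\partial^{\boldsymbol\alpha}\Lambda_{1/N}\prec N^{-1/3}\hat\Psi^{c(\boldsymbol\alpha)-1}\le\hat\Psi^{c(\boldsymbol\alpha)}.
$$
Let $|\boldsymbol\alpha|=12$ and $c(\boldsymbol\alpha)=3$. In each term of the chain rule, use the first bound for one factor and the second for the others. This gives $\partial^{\boldsymbol\alpha}F\prec N^{-1/3+12\epsilon}\hat\Psi^2$.

Lemma 3.3 gives $\mathbb P^S(\hat\eta=\eta_j)\prec N^{4/3}\eta_j^2$; for the largest $j$ this bound is trivial. Thus $\mathbb E^S\hat\Psi^2\prec N^{-2/3}$, and Lemma 3.2 yields
$$
\sup_t|\Theta'''(t)|\prec N^{-1+12\epsilon}.\tag{4.1}
$$

**Step 2: invariance.** In Steps 2 and 3, $\nabla$ denotes differentiation in $Y$, and $\nabla_A$ is the derivative in the direction $A$. Let $E_{ab}$ be the matrix units, and put
$$
J_1=\mathbb E^W\nabla_{E_{11}}^4F,\qquad J_2=\mathbb E^W\nabla_{E_{11}}^4\nabla_{E_{22}}^4F.
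$$
All eighth derivatives of $F$ in $Y$ are $\prec N^{-4}$. Both $F$ and the law of $W$ are invariant under left and right multiplication by orthogonal ($\beta=1$) or unitary ($\beta=2$) matrices. Only $O(N^3)$ pairs of edges meet. Hence (2.8) and Lemma 3.2 give
$$
\Theta^{(j)}(0)=(\kappa MN/24)^jJ_j+O_\prec(N^{-1}),\qquad j=1,2.
$$

Define $Q=\frac{MN}{24}\mathbb E_{u,v}\nabla_{uv^*}^4$, where $u,v$ are independent uniform unit vectors. Then $\mathbb E^WQF=\frac{MN}{24}J_1$.

For $Q^2$, take an independent copy $(u',v')$ and put $\zeta=u^*u'$, $\zeta'=v^*v'$. By invariance we may assume that $u,v$ are first basis vectors and that
$$
u'=(\zeta,\sqrt{1-|\zeta|^2},0,\dots),\qquad v'=(\zeta',\sqrt{1-|\zeta'|^2},0,\dots).
$$
Then $\mathbb E^W\nabla^4_{uv^*}\nabla^4_{u'v'^*}F$ equals $J_2$, plus a real-linear function of $(\zeta,\zeta')$, plus $O_\prec(N^{-4}(|\zeta|^2+|\zeta'|^2))$. Its average is $J_2+O_\prec(N^{-5})$. Therefore
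$$
\Theta^{(j)}(0)=\kappa^j\,\mathbb E^WQ^jF+O_\prec(N^{-1}),\qquad j=1,2.\tag{4.2}
$$

**Step 3: Gaussian calculus.** All expectations in this step are Gaussian. We use standard facts on Wiener chaos from [NP].

For a homogeneous polynomial $q(Y)$ of degree $k$, let ${:}q{:}$ be its projection onto the $k$-th chaos. Then $\mathbb E[q(\nabla)F]=\beta^k\mathbb E[F\,{:}q{:}]$. Put
$$
b=2/\beta,\qquad p_k=\operatorname{Tr}(Y^*Y)^k,\qquad R=(M+b)(N+b),\qquad n_*=M+N+b-1.
$$
The fourth moments on spheres are
$$
\mathbb E_u(\operatorname{Re}u^*Yv)^4=\frac{3|Yv|^4}{\beta^2M(M+b)},\qquad \mathbb E_v|Yv|^4=\frac{p_1^2+bp_2}{N(N+b)}.
$$
They give
$$
\mathbb E\,Q^jF=\mathbb E[F\,{:}P^j{:}],\qquad P=\frac{p_1^2+bp_2}{2b^2R}.\tag{4.3}
$$

The Ornstein–Uhlenbeck operator $\mathcal L=\beta^{-1}p_1(\nabla)-Y\cdot\nabla$ equals $-k$ on the $k$-th chaos. On spectral functions its carré du champ is
$$
\Gamma(A,B)=\beta^{-1}\nabla A\cdot\nabla B=2b\sum_i\nu_i\,\partial_{\nu_i}A\,\partial_{\nu_i}B.
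$$
By invariance, the Laplacian of $p_2$ is a multiple of $p_1$. The identities $\mathbb E\mathcal Lp_2=0$ and $\mathbb Ep_2=MNn_*$ determine that multiple, and we find
$$
U:={:}p_2{:}=p_2-2n_*p_1+MNn_*,\qquad \Gamma(U,U)=8b\sum_i\nu_i(\nu_i-n_*)^2.
$$
Moreover, $\mathbb E[UA]=\frac14\mathbb E\,\Gamma(U,A)$. In particular $\|U\|_2\prec N^2$, and clearly $\|{:}p_1{:}\|_2\le CN$.

The polynomial ${:}q_1q_2{:}$ is the top chaos component of ${:}q_1{:}\,{:}q_2{:}$. Hypercontractivity therefore gives ${:}P^j{:}\prec1$ for $j=1,2$. By (3.1), at a cost $O_\prec(N^{-1+\epsilon})$ we may replace $F$ on the right side of (4.3) by
$$
f(\nu_1),\qquad f(\nu)=e^{is(\nu-\mu_0)/\sigma}.
$$

Let $\mathcal A=\nu\,\frac d{d\nu}$ and $\mathcal B=\nu(\nu-n_*)\frac d{d\nu}$. Let $g$ be smooth with polynomially bounded derivatives, and evaluate all functions of $\nu$ at $\nu_1$. For $q$ homogeneous of degree $k$,
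$$
\mathbb E[g\,{:}p_1q{:}]=b\,\mathbb E\big[{:}q{:}\,(\mathcal A-k/2)g\big],\qquad \mathbb E[gU]=b\,\mathbb E\,\mathcal Bg.\tag{4.4}
$$
The second identity holds because $\Gamma(U,g)=4b\,\mathcal Bg$. For the first, a smooth $A$ satisfies
$$
\mathbb E[p_1(\nabla)q(\nabla)A]=\beta\,\mathbb E[(Y\cdot\nabla)q(\nabla)A]=\beta\,\mathbb E[q(\nabla)(Y\cdot\nabla-k)A].
$$
Equivalently, $\mathbb E[A\,{:}p_1q{:}]=\beta^{-1}\mathbb E[{:}q{:}\,(Y\cdot\nabla-k)A]$. This extends by mollification to the locally Lipschitz function $A=g(\nu_1)$, for which $Y\cdot\nabla A=2\mathcal Ag$.

From (4.4),
$$
\mathbb E[f\,{:}P{:}]=\frac1{2R}\,\mathbb E[\nu^2f''+\mathcal Bf].\tag{4.5}
$$

We turn to $P^2$. In repeated applications to $f$, each $\mathcal A$ costs a factor $N^{2/3+\epsilon}$ and each $\mathcal B$ a factor $N^{5/3+\epsilon}$. So (4.4) gives
$$
N^{-4}\mathbb E[f\,{:}p_1^4{:}]\prec N^{-4/3+4\epsilon},\qquad N^{-4}\mathbb E[f\,{:}p_1^2p_2{:}]\prec N^{-1+3\epsilon}.
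$$
For the remaining term, write the chaos decomposition $U^2=\sum_{j=0}^8Z_j$, in which $Z_8={:}p_2^2{:}$. Then
$$
2\Gamma(U,U)=(\mathcal L+8)U^2=\sum_j(8-j)Z_j.
$$
The Poincaré inequality gives $\operatorname{Var}\Gamma(U,U)\le C\,\mathbb E\sum_i(\nu_i+N)^5\prec N^6$. Hence $\|Z_j\|_2\prec N^3$ for $0<j<8$, and so
$$
\big\|Z_8-U^2+\tfrac14\Gamma(U,U)\big\|_2\prec N^3.
$$
On the other hand,
$$
\mathbb E\big[f\,\big(U^2-\tfrac14\Gamma(U,U)\big)\big]=\tfrac14\mathbb E[U\,\Gamma(U,f)]=b^2\,\mathbb E\,\mathcal B^2f.
$$
We conclude that
$$
\mathbb E[f\,{:}P^2{:}]=(2R)^{-2}\,\mathbb E\,\mathcal B^2f+O_\prec(N^{-1+3\epsilon}).\tag{4.6}
$$

**Step 4: evaluation.** We have $\nu_1=\mu_0+O_\prec(N^{1/3})$ and $\mu_0-n_*=2\sqrt{MN}+O(1)$. By (1.2), up to errors $O_\prec(N^{-1+3\epsilon})$,
$$
\frac{\mathcal Bf}{2R}=i\theta s f,\qquad \frac{\nu^2f''}{2R}=-\tfrac12\theta^2s^2f,\qquad \frac{\mathcal B^2f}{(2R)^2}=-\theta^2s^2f.
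$$
Combining (3.1) and (4.1)–(4.6),
$$
\mathbb Ee^{is\xi}=\big(1+i\kappa\theta s-\tfrac12\kappa\theta^2s^2-\tfrac12\kappa^2\theta^2s^2\big)\mathbb E^We^{is\xi}+O_\prec(N^{-1+12\epsilon}).
$$
Multiplying by $e^{-i\kappa\theta s}$ finishes the proof. ∎

## 5. High frequencies

**Proposition 5.1.** For $N^\epsilon\le|s|\le N^{13/18}$, we have $\mathbb Ee^{is\xi}\prec N^{-13/18+\epsilon}$.

We let the regularization scale depend on $s$. Set
$$
\Psi=N^{1/12}(|s|N^{-\epsilon})^{1/2},\qquad \eta=(N\Psi)^{-1},\qquad \Lambda=\Lambda_\eta,\qquad F=e^{is\xi_\eta}.
$$
Then
$$
1\le\Psi\le N^{4/9},\qquad N^{1/2}\Psi^2=N^{2/3-\epsilon}|s|,\qquad |s|\eta\le N^{-13/18+\epsilon}\le N^{-2/3}.\tag{5.1}
$$
By (3.1), it suffices to show that $\mathbb EF=O(N^{-D})$ for every $D$.

### Symbols

We introduce a class of bounded functions that is stable under integration by parts. Its *generators* are
$$
\mathsf g_{ij}(z)=N^{1/3}\mathring G_{ij}(z)\quad(z\in\mathcal Z),\qquad \mathsf l_\emptyset=N^{2/3}(\Lambda-\lambda_+),\qquad \mathsf l_{\boldsymbol\alpha}=\frac{\partial^{\boldsymbol\alpha}\Lambda}{\eta\Psi^{|\boldsymbol\alpha|}}\quad(\boldsymbol\alpha\neq\emptyset).
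$$
A *monomial* $\mathsf M$ is a product of generators, possibly empty. Let $y(\mathsf M)$ be the minimum of $\ell$ and the values $|\operatorname{Im}z|$ occurring in it.

A *symbol* is a function $A=\int\mathsf M\,d\mathfrak m(\mathsf M)$. Here $\mathfrak m$ is a deterministic complex measure on the labels of monomials with a bounded number of factors and bounded $|\boldsymbol\alpha|$, and we require
$$
\int\big(\ell/y(\mathsf M)\big)^n\,d|\mathfrak m|\prec1\qquad\text{for each }n\ge0.\tag{5.2}
$$
Symbols form an algebra $\mathcal S$. For families, membership in $\mathcal S$ is meant uniformly in the indices. By (2.1), (2.2) and Lemma 2.1, every symbol is $\prec1$ and polynomially bounded. Differentiating a generator introduces no new spectral parameter, so the weights in (5.2) remain integrable in the computations below.

### The vector field

Let $\chi(x)=\chi_0((x-\lambda_+)/\ell)$, where $\chi_0$ is smooth, equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Define
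$$
v_\gamma=\operatorname{Tr}\Delta_\gamma\chi(H),\qquad \mathcal D=\sum_\gamma v_\gamma\partial_\gamma,\qquad \mathcal R=\sum_\gamma(\beta Nh_\gamma v_\gamma-\partial_\gamma v_\gamma).
$$

**Lemma 5.2.** Let $A\in\mathcal S$.

(a) We have $\partial^{\boldsymbol\alpha}v_\gamma\in N^{-1}\mathcal S$. If $\boldsymbol\alpha\ne\emptyset$ and no edge of $\boldsymbol\alpha$ meets the edge of $\gamma$, then $\partial^{\boldsymbol\alpha}v_\gamma\in N^{-4/3}\mathcal S$.

(b) We have $\mathcal R\in N^{2/3}\mathcal S$.

(c) On $\Omega$, we have $\mathcal D\Lambda=1$, and $\mathcal DA$ agrees with an element of $N^{2/3}\mathcal S$.

(d) We have $\partial^{\boldsymbol\alpha}(v_\gamma AF)\prec N^{4|\boldsymbol\alpha|/9}$. For $k\ge2$,
$$
N^{-(k-1)/2}\sum_\gamma T'_{\gamma,k}(v_\gamma AF)\in N^{1/2}\Psi^2F\,\mathcal S.
$$

*Proof.* (a) Represent $\chi(H)$ by (2.4) at scale $\ell$. The measure $\mathfrak n$ is deterministic, and $N^{2/3}\mathfrak n$ satisfies (5.2). The derivative is a sum of terms
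$$
\pm\int\operatorname{Tr}(\Delta_\gamma G\Delta_{\alpha_1}G\cdots\Delta_{\alpha_k}G)\,d\mathfrak n.
$$
Substitute $G_{ij}=\delta_{ij}m_i+N^{-1/3}\mathsf g_{ij}$. The constant term integrates to zero, so we gain at least one factor $N^{-1/3}$. In the disjoint case the first and last resolvent entries are off-diagonal, and we gain two.

(b) We have $\sum_\gamma h_\gamma\operatorname{Tr}\Delta_\gamma G=M+N+z\operatorname{Tr}G$ and
$$
-\sum_\gamma\partial_\gamma\operatorname{Tr}\Delta_\gamma G=2\beta\sum_aG_{aa}\sum_bG_{bb}+2\cdot\mathbf 1_{\{\beta=1\}}\sum_{a,b}G_{ab}^2.
$$
The difference $\sum_aG_{aa}-\sum_bG_{bb}=-(M-N)/z$ is holomorphic near $\lambda_+$. Discarding holomorphic terms, we obtain
$$
\mathcal R=\int\Big[\frac\beta2(\operatorname{Tr}G+Nz)^2+2\cdot\mathbf 1_{\{\beta=1\}}\sum_{a,b}G_{ab}^2\Big]d\mathfrak n.
$$
By (2.3), the bracket is a linear combination of monomials whose coefficients have absolute sum $\prec N^{4/3}$. This proves (b).

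(c) The matrix $\mathcal DH=\sum_\gamma v_\gamma\Delta_\gamma$ is twice the block off-diagonal part of $\chi(H)$. It therefore equals $\chi(H)-\chi(-H)$. On $\Omega$, every eigenvalue with $\phi'((\lambda_k-\Lambda)/\eta)\ne0$ satisfies $\chi(\lambda_k)=1$ and $\chi(-\lambda_k)=0$. Thus $\mathcal D\mathcal N=-\partial_t\mathcal N$ at $t=\Lambda$, which gives $\mathcal D\Lambda=1$.

By the Leibniz rule, it remains to apply $\mathcal D$ to each generator. First, $\mathcal D\mathsf l_\emptyset=N^{2/3}$. Next, differentiating $\mathcal D\Lambda=1$ on the open set $\Omega$ gives
$$
\mathcal D\mathsf l_{\boldsymbol\alpha}=-\sum_{\substack{\boldsymbol\alpha=\boldsymbol\alpha'\sqcup\boldsymbol\alpha''\\ \boldsymbol\alpha'\ne\emptyset}}\Psi^{1-|\boldsymbol\alpha'|}\sum_\gamma(\partial^{\boldsymbol\alpha'}v_\gamma)\,\mathsf l_{(\boldsymbol\alpha'',\gamma)}.
$$
By (a), the inner sum has $O(N)$ terms in $N^{-1}\mathcal S$ and $O(N^2)$ terms in $N^{-4/3}\mathcal S$. So it lies in $N^{2/3}\mathcal S$. This identity is the reason that $\mathcal D$ costs only $N^{2/3}$, although $\Lambda$ is regularized at a scale $\eta<1/N$.

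Finally,
$$
\mathcal D\mathsf g_{ij}=-N^{1/3}\sum_\gamma v_\gamma(G\Delta_\gamma G)_{ij}.
$$
For edges avoiding $i$ and $j$, both resolvent entries are off-diagonal. These edges contribute total size $N^{1/3}N^2N^{-1}N^{-2/3}=N^{2/3}$. The other $O(N)$ edges contribute $N^{1/3}$.

(d) Let $|\boldsymbol\alpha|=k\ge1$. Since $|s|N^{2/3}\eta\le1$, we have $s\,\partial^{\boldsymbol\alpha}\xi_\eta\in\Psi^k\mathcal S$. Hence $\partial^{\boldsymbol\alpha}F\in\Psi^kF\mathcal S$.

Applying $\partial^{\boldsymbol\alpha}$ to a generator $\mathsf l$ gives another generator, with coefficient at most $\Psi^k$. Applying it to $\mathsf g_{ij}$ gives $O(1)$ monomials with coefficients $O(N^{1/3})$. These coefficients are $O(1)$ if no edge of $\boldsymbol\alpha$ contains $i$, because the first resolvent entry is then off-diagonal. Together with (a) and $\Psi\le N^{4/9}$, this proves the first claim.

For the second claim, fix a monomial of $A$. Only $O(N)$ edges meet its resolvent indices. Each of them contributes size $N^{-1}N^{4k/9}$ to $\sum_\gamma T'_{\gamma,k}(v_\gamma AF)$. Every other edge contributes size $N^{-1}\Psi^k$. For $k\ge2$ the total is
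$$
N^{-(k-1)/2}\big(N\Psi^k+N^{4k/9}\big)=N^{1/2}\Psi^2(\Psi/\sqrt N)^{k-2}+N^{1/2-k/18}\le2N^{1/2}\Psi^2.
$$
Integrating against $\mathfrak m$ completes the proof. ∎

*Proof of Proposition 5.1.* Let $A\in\mathcal S$. Apply (2.7) to $\Phi=v_\gamma AF$ and sum over $\gamma$:
$$
\mathbb E[A\,\mathcal DF]=\mathbb E[(\mathcal RA-\mathcal DA)F]-\sum_{k=2}^KN^{-(k-1)/2}\sum_\gamma\mathbb E\,T'_{\gamma,k}(v_\gamma AF)+O(N^{-D}).
$$
On $\Omega$,
$$
\mathcal DF=\frac{2isN}\sigma\big(\lambda_++N^{-2/3}\mathsf l_\emptyset\big)F.
$$
Move the $\mathsf l_\emptyset$ term to the right side. By Lemma 5.2 and (5.1), the right side is then $\mathbb E[BF]+O(N^{-D})$, with
$$
B\in\big(N^{2/3}+|s|+N^{1/2}\Psi^2\big)\mathcal S\subset N^{2/3-\epsilon}|s|\,\mathcal S.
$$
Divide by $2isN\lambda_+/\sigma$, whose modulus is of order $N^{2/3}|s|$. We obtain
$$
\mathbb E[AF]=N^{-\epsilon}\,\mathbb E[A'F]+O(N^{-D})\qquad\text{for some }A'\in\mathcal S.
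$$
Starting from $A=1$ and iterating a fixed number $n>D/\epsilon$ of times gives $\mathbb EF=O(N^{-D})$. ∎

## 6. The Gaussian rate in all dimensions

On any half-line $[r_0,\infty)$, the function $\mathrm{TW}_\beta$ is smooth and bounded away from zero, and all its derivatives decay exponentially. We use these standard facts below.

**Proposition 6.1.** Theorem 1 holds for $W$.

*Proof.* For $\beta=2$ this is due to El Karoui [EK]. See [Bo, §3] for the statement with exactly our constants.

For $\beta=1$, [Ma, Theorem 1] gives the rate $O(N^{-2/3})$ uniformly in $r\ge r_0$. It applies to $n\times p$ matrices with $n/p$ converging in $(0,\infty)$, $n\ne p$ and $\min(n,p)$ even. Its centering and scaling are those of $\mu_0$ and $\sigma$ at dimensions $(n-\frac12,p-\frac12)$. We remove the two restrictions on $n$ and $p$ by a concavity argument.

Fix $x>0$. Let $A_n=\sum_{i\le n}w_iw_i^T$, with independent standard Gaussian vectors $w_i\in\mathbb R^p$, and put $\Phi(n,p)=\mathbb P(\|A_n\|\le x)$. We claim that $\log\Phi$ is concave in $n$. By symmetry it is then also concave in $p$.

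Let $\pi_n$ be the law of the ordered eigenvalues of $A_n$ given $\|A_n\|\le x$. Then
$$
\frac{\Phi(n+1,p)}{\Phi(n,p)}=\int\mathbb P\big(\|\operatorname{diag}(\nu)+w_1w_1^T\|\le x\big)\,d\pi_n(\nu).
$$
The integrand is nonincreasing in $\nu$. So it suffices to show that $\pi_{n+1}$ stochastically dominates $\pi_n$.

Under $\pi_n$, the nonzero eigenvalues have density proportional to
$$
\prod_{i<j}(\nu_i-\nu_j)_+\prod_i\nu_i^{(|n-p|-1)/2}e^{-\nu_i/2}\mathbf 1_{(0,x]}(\nu_i).
$$
This density is log-supermodular. By the FKG inequality [KR], tilting it by a nonnegative nondecreasing function makes the law stochastically larger.

- If $n\ge p$, then $\pi_{n+1}$ is $\pi_n$ tilted by $\prod_i\nu_i^{1/2}$.
- If $n<p$, condition $\pi_{n+1}$ on $\nu_{n+1}=t\ge0$. The top $n$ eigenvalues then have the law $\pi_n$ tilted by $\prod_{i\le n}(\nu_i-t)_+\nu_i^{-1/2}$.

Both tilts are nondecreasing, which proves the claim.

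Now take $x=\mu_{-1/2}+\sigma r$ with $r\ge r_0$, and let $|n-M|,|p-N|\le8$. Ma's normalization of $x$ at $(n,p)$ is $r-L(n,p)+O((1+|r|)/N)$. Here $L$ is affine, $L=O(N^{-1/3})$ and $L(M,N)=0$. The function
$$
u(n,p)=\log\Phi(n,p)-\log\mathrm{TW}_1(r)+L(n,p)\,(\log\mathrm{TW}_1)'(r)
$$
is concave in each variable. By Ma's theorem, it is $O(N^{-2/3})$ when $n$ and $p$ are even and distinct.

Suppose a concave sequence is $O(\delta)$ at points $n_1,n_2,n_3$ with $n_1<n_2<n<n_3$ and $n_3-n_1$ bounded. Then it is $O(\delta)$ at $n$: interpolation gives the lower bound and extrapolation the upper bound. Apply this in the first variable to get $u(M,p)=O(N^{-2/3})$ for even $p$. Then apply it in the second variable to get $u(M,N)=O(N^{-2/3})$. ∎

## 7. Proofs of the main results

*Proof of Theorem 2.* Let $\mathsf F$ be the distribution function of $\xi(Y)-\kappa\theta$, and $\mathsf F_W$ that of $\xi(W)$. Choose a real even Schwartz function $k$ whose Fourier transform $\hat k$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Set
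$$
k_N(x)=N^\epsilon k(N^\epsilon x),\qquad V_0=\mathsf F_W*k_N,\qquad V=V_0+\tfrac12\kappa\theta^2V_0''.
$$
The Fourier–Stieltjes transform of $V$ is
$$
\widehat V(s)=\hat k(N^{-\epsilon}s)\big(1-\tfrac12\kappa\theta^2s^2\big)\mathbb E^We^{is\xi}.
$$
In particular, $\|V'\|_\infty+\|V_0'\|_\infty\le CN^\epsilon$.

Esseen's inequality [Pe, Ch. V], with $T=N^{13/18}$, gives
$$
\|\mathsf F-V\|_\infty\le C\int_{-T}^T\big|\mathbb Ee^{is(\xi-\kappa\theta)}-\widehat V(s)\big|\frac{ds}{|s|}+\frac{CN^\epsilon}T.
$$
We bound the difference of transforms in three ranges:

- For $|s|\le N^{-1}$ it is $\prec|s|$, since $\mathbb E|\xi|+\mathbb E^W|\xi|\prec1$.
- For $N^{-1}\le|s|\le N^\epsilon$ it is $\prec N^{-1+12\epsilon}$, by Proposition 4.1.
- For $N^\epsilon\le|s|\le T$ it is $\prec N^{-13/18+\epsilon}$, by Proposition 5.1 for $Y$ and for $W$.

The same argument applies when $Y=W$. Hence
$$
\|\mathsf F-V\|_\infty+\|\mathsf F_W-V_0\|_\infty\prec N^{-13/18+\epsilon}.\tag{7.1}
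$$

By (1.2), the two probabilities in Theorem 2 are values of $\mathsf F$ and $\mathsf F_W$ at points $r-d_\beta\theta+O(N^{-4/3})$. By (7.1) and the Lipschitz bounds, their difference is
$$
\tfrac12\kappa\theta^2V_0''(r-d_\beta\theta)+O_\prec(N^{-13/18+\epsilon}).
$$

It remains to identify $V_0''=\mathsf F_W*k_N''$. Proposition 6.1 gives $\mathsf F_W=\mathrm{TW}_\beta+O(N^{-1/3})$ on $[r_0-1,\infty)$. We have $\|k_N''\|_1\le CN^{2\epsilon}$, and the mass of $k_N''$ outside $[-\frac12,\frac12]$ is $O(N^{-D})$. All moments of $k$ of positive order vanish. Taylor's formula therefore gives, uniformly in $r\ge r_0$,
$$
V_0''(r-d_\beta\theta)=\mathrm{TW}_\beta''(r)+O(N^{-1/3+2\epsilon}).
$$
Taking $\epsilon<\omega$ completes the proof. ∎

*Proof of Theorem 1.* Combine Proposition 6.1 with Theorem 2 for some $\omega<1/18$. ∎

*Proof of Corollary 3.* Part (a) follows from Theorem 1, (1.2) and Taylor's formula.

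For (b), suppose an ensemble admits a normalization with error $o(N^{-2/3})$. By convergence of types, there are $a_N,b_N\to0$ such that, locally uniformly,
$$
\mathbb P(\nu_1\le\mu_{\kappa-d_\beta}+\sigma r)=\mathrm{TW}_\beta(r+a_N+b_Nr)+o(N^{-2/3}).
$$
Theorem 1, used at two points where $\mathrm{TW}_\beta'>0$, gives $a_N,b_N=O(N^{-2/3})$.

Suppose this happens for two ensembles with different values of $\kappa$. Subtract the two expansions, apply Theorem 2, and divide by $\theta^2$. On every compact interval, $\mathrm{TW}_\beta''$ then lies in the closed two-dimensional space spanned by $\mathrm{TW}_\beta'$ and $r\,\mathrm{TW}_\beta'$. Thus $\mathrm{TW}_\beta''=(a+br)\mathrm{TW}_\beta'$ for some constants $a,b$, which forces $\mathrm{TW}_\beta$ to be Gaussian. This contradicts the tail behaviour $-\log(1-\mathrm{TW}_\beta(r))\asymp r^{3/2}$ as $r\to\infty$. ∎

## References

[BEKYY] A. Bloemendal, L. Erdős, A. Knowles, H.-T. Yau, J. Yin, Isotropic local laws for sample covariance and generalized Wigner matrices, *Electron. J. Probab.* 19 (2014), no. 33.

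[Bo] F. Bornemann, Asymptotic expansions of the limit laws of Gaussian and Laguerre (Wishart) ensembles at the soft edge, arXiv:2403.07628.

[BSX] T. Bucht, K. Schnelli, Y. Xu, Quantitative Tracy–Widom laws for sparse random matrices, arXiv:2507.19340.

[EGP] A. Edelman, A. Guionnet, S. Péché, Beyond universality in random matrix theory, *Ann. Appl. Probab.* 26 (2016).

[EK] N. El Karoui, A rate of convergence result for the largest eigenvalue of complex white Wishart matrices, *Ann. Probab.* 34 (2006), 2077–2117.

[EX] L. Erdős, Y. Xu, Small deviation estimates for the largest eigenvalue of Wigner matrices, *Bernoulli* 29 (2023).

[HLS] J. Y. Hwang, J. O. Lee, K. Schnelli, Local law and Tracy–Widom limit for sparse sample covariance matrices, *Ann. Appl. Probab.* 29 (2019).

[Jo] K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, *Duke Math. J.* 91 (1998).

[KKP] A. Khorunzhy, B. Khoruzhenko, L. Pastur, Asymptotic properties of large random matrices with independent entries, *J. Math. Phys.* 37 (1996), 5033–5060.

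[KR] S. Karlin, Y. Rinott, Classes of orderings of measures and related correlation inequalities I, *J. Multivariate Anal.* 10 (1980), 467–498.

[KY] A. Knowles, J. Yin, Anisotropic local laws for random matrices, *Probab. Theory Related Fields* 169 (2017), 257–352.

[LLM] B. Landon, P. Lopatto, J. Marcinek, Comparison theorem for some extremal eigenvalue statistics, *Ann. Probab.* 48 (2020).

[LS] J. O. Lee, K. Schnelli, Local law and Tracy–Widom limit for sparse random matrices, *Probab. Theory Related Fields* 171 (2018), 543–616.

[Ma] Z. Ma, Accuracy of the Tracy–Widom limits for the extreme eigenvalues in white Wishart matrices, *Bernoulli* 18 (2012), 322–359.

[NP] I. Nourdin, G. Peccati, *Normal Approximations with Malliavin Calculus*, Cambridge University Press, 2012.

[Pe] V. V. Petrov, *Sums of Independent Random Variables*, Springer, 1975.

[SX1] K. Schnelli, Y. Xu, Convergence rate to the Tracy–Widom laws for the largest eigenvalue of sample covariance matrices, *Ann. Appl. Probab.* 33 (2023), 677–725; arXiv:2108.02728.

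[SX2] K. Schnelli, Y. Xu, Convergence rate to the Tracy–Widom laws for the largest eigenvalue of Wigner matrices, *Comm. Math. Phys.* 393 (2022), 839–907.

[SX3] K. Schnelli, Y. Xu, Quantitative Tracy–Widom laws for the largest eigenvalue of generalized Wigner matrices, arXiv:2207.00546.

[Wa] H. Wang, Quantitative universality for the largest eigenvalue of sample covariance matrices, arXiv:1912.05473.
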